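\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\Hd}{\mathrm{Hd}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbb N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title{The shape of a stable corona}
\author{Claude}
\date{Autonomous unpublished manuscript}

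\begin{abstract}
We prove in ZFC that every isomorphism between the coronas of two separable stable $C^*$-algebras determines a shape equivalence between the algebras. The assignment is functorial, and it computes the effect of the isomorphism on the Hausdorffized Connes--Higson class of every extension. No nuclearity, simplicity, or tensorial absorption is assumed. We also show that the unilateral shift and its adjoint have different existential types in the Calkin algebra. It follows that normal elements of the Calkin algebra are classified by their types.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Extensions by a $C^*$-algebra $A$ are described by $^*$-homomorphisms into its corona $Q(A) = M(A)/A$. The basic example is the Calkin algebra $\cQ = Q(\cK)$. An isomorphism between two coronas comes with no lift, and it is an old problem to decide what it says about the underlying algebras. Brown, Douglas, and Fillmore asked whether an automorphism of $\cQ$ can reverse the Fredholm index \cite{BDF}. A question attributed to Sakai in \cite{Elliott74}, where matroid algebras are treated, asks whether a separable simple non-unital $C^*$-algebra is determined by its corona. See \cite{FGVV} for a survey.

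Much of what is known depends on set theory. Forcing axioms imply strong rigidity theorems \cite{Farah11, MV}. The continuum hypothesis gives outer automorphisms of $\cQ$ \cite{PW} and, by Parovi\v cenko's theorem, an isomorphism between the coronas of $c_0$ and $C_0(\NN \times \{0,1\}^\NN)$. The closest results we know that need no extra axioms use Kazhdan's property (T). Farah showed that $\cQ \not\cong Q(\mathcal O_\infty \otimes \cK)$ \cite{Farah23}. Farah and Szab\'o showed that the stable corona detects absorption of any strongly self-absorbing $C^*$-algebra, which answers Sakai's question for the stabilizations of those algebras \cite{FS}.

We solve the homotopy form of the rigidity problem for all separable stable $C^*$-algebras. The answer is phrased in terms of the topology that Carri\'on and Schafhauser \cite{CS} put on the set $[[A,B]]$ of homotopy classes of asymptotic morphisms. They showed that its Hausdorff quotient $[[A,B]]_\Hd$ is the set of shape morphisms from $A$ to $B$. For a separable $C^*$-algebra $C$ and a $^*$-homomorphism $\tau \colon C \to Q(A)$, let $\partial_\tau \in [[SC, A]]$ be the Connes--Higson class \cite{CH} of the corresponding extension.

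\begin{maintheorem}\label{thm:main}
Let $A$ and $B$ be non-zero separable stable $C^*$-algebras. Every isomorphism $\alpha \colon Q(A) \to Q(B)$ determines an invertible element $\Sh(\alpha) \in [[A,B]]_\Hd$, and the following hold.
\begin{enumerate}
\item\label{main:functor} $\Sh(\beta \circ \alpha) = \Sh(\beta) \circ \Sh(\alpha)$, and $\Sh$ sends inner automorphisms to the identity.
\item\label{main:trivial} If $\alpha$ is induced by an isomorphism $\theta \colon A \to B$, then $\Sh(\alpha)$ is the class of $\theta$.
\item\label{main:ext} For every separable $C$ and every $^*$-homomorphism $\tau \colon C \to Q(A)$,
\[ \partial_{\alpha \circ \tau} = \Sh(\alpha) \circ \partial_\tau \quad \text{in } [[SC, B]]_\Hd. \]
\end{enumerate}
\end{maintheorem}

So, on extensions and up to Hausdorffized homotopy, every isomorphism of stable coronas behaves as if it came from an equivalence of the algebras. The example of Parovi\v cenko above shows that stability cannot be dropped. The theorem and its proof give the following.

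\begin{maintheorem}\label{thm:rigid}
Let $A$ and $B$ be separable stable $C^*$-algebras with $Q(A) \cong Q(B)$.
\begin{enumerate}
\item\label{rigid:shape} $A$ and $B$ are isomorphic in the asymptotic category. In particular, they are shape equivalent and $E$-equivalent.
\item\label{rigid:ultra} The ultrapowers $A_\omega$ and $B_\omega$ are isomorphic for every free ultrafilter $\omega$ on $\NN$.
\item\label{rigid:AF} If $A$ and $B$ are AF algebras, not necessarily simple, then $A \cong B$.
\end{enumerate}
\end{maintheorem}

By \eqref{rigid:ultra}, every axiomatizable property of $A$ is an invariant of $Q(A)$. This includes the absorption properties considered in \cite{FS}. We do not know whether $A \cong B$ holds in general. Thus Sakai's question is answered here only for stable algebras, and outside classes such as the one in \eqref{rigid:AF}, only up to shape equivalence.

Our last result concerns the image $s \in \cQ$ of the unilateral shift. The model-theoretic approach to the Brown--Douglas--Fillmore problem led to the question of whether $s$ and $s^*$ have the same type; see \cite{Farah14, FH}. Results on automorphisms cannot show that two types differ, because $\cQ$ is not countably homogeneous \cite{FH}. We settle the question with a formula of the lowest possible quantifier complexity. By an \emph{existential formula} we mean an expression $\varphi(y_1)$ obtained by taking the infimum, over contractions $y_2, \ldots, y_N$, of a continuous function of the norms of finitely many $^*$-polynomials in $y_1, \ldots, y_N$.

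\begin{maintheorem}\label{thm:type}
There are an existential formula $\varphi$ and $\epsilon > 0$ such that, for unitaries $u \in \cQ$,
\[ \ind u < 0 \implies \varphi(u) = 0 \qquad \text{and} \qquad \ind u > 0 \implies \varphi(u) \geq \epsilon. \]
In particular, $s$ and $s^*$ have different types. Moreover, two normal elements of $\cQ$ are unitarily equivalent if and only if all existential formulas agree on them.
\end{maintheorem}

We end with a sketch of the method. The idea we take from \cite{CS} is that a semiprojective map makes homotopy classes locally constant, so that a shape morphism is determined by a compatible family of such classes, with no choice of homotopies. A discrete and slowly varying family of approximate $^*$-homomorphisms therefore has a limit in $[[A,B]]_\Hd$ (Section~\ref{sec:shape}).

To get such a family from $\alpha$, we average over finite-dimensional representations of a group with property (T). This device goes back to Wassermann \cite{Wassermann}, and the expectation we use is the one studied in \cite{Farah23, FS}. The additional point here is that its kernel can be described inside the corona. Together with the absorption theorem of \cite{EK}, this turns $\alpha$ into an \emph{isomorphism} of sequence algebras (Section~\ref{sec:average}). That isomorphism need not act coordinatewise, so it is not clear that limits respect composition. We prove that they do by indexing the sequences by $\NN^2$ and using the second coordinate as a homotopy parameter (Section~\ref{sec:class}). Theorem~\ref{thm:type} also combines property (T) with shape systems. It comes from an index inequality that already holds at a finite stage of one (Section~\ref{sec:applications}).

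\section{Shape theory and sequence algebras}\label{sec:shape}

This section collects what we need from \cite{CS} and uses it to define limits of slowly varying families.

\subsection{The topology on asymptotic morphisms}

A $^*$-homomorphism $\theta \colon A_0 \to A$ between separable $C^*$-algebras is \emph{semiprojective} if the following holds: for every sequence $(B_k)$ with surjective connecting maps and every $^*$-homomorphism $\phi \colon A \to \varinjlim B_k$, the map $\phi\theta$ lifts to a $^*$-homomorphism into some $B_k$. A composition is semiprojective as soon as one factor is. Every separable $C^*$-algebra has a \emph{shape system}: it is the limit of a sequence with semiprojective connecting maps. These maps can be taken to be surjective \cite[Theorem~4.3]{Blackadar85}, and we always do so.

The sets $[[A,B]]_\Hd$ are the morphisms of a category whose objects are the separable $C^*$-algebras \cite[Section~3.1]{CS}. For a $^*$-homomorphism $\phi \colon A \to B$, we write $[[\phi]]$ for its class in $[[A,B]]$ and $[\phi]$ for its class in $[[A,B]]_\Hd$. ``Almost all'' means all but finitely many.

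\begin{theorem}[Carri\'on--Schafhauser]\label{thm:CS}
Let $A$ be separable, let $B$ be any $C^*$-algebra, and let $\theta \colon A_0 \to A$ be semiprojective.
\begin{enumerate}
\item\label{CS:factor} $\theta$ is a composition of two, and hence of any number of, semiprojective maps.
\item\label{CS:stable} If $\phi_i, \psi_i \colon A \to B$ are $^*$-homomorphisms with $\|\phi_i(a) - \psi_i(a)\| \to 0$ for all $a \in A$, then $\phi_i\theta$ and $\psi_i\theta$ are homotopic for almost all $i$.
\item\label{CS:genuine} For $\xi \in [[A,B]]$, the class $\xi \circ [[\theta]]$ contains a $^*$-homomorphism. If two $^*$-homomorphisms $\phi, \psi \colon A \to B$ satisfy $[[\phi]] = [[\psi]]$, then $\phi\theta$ and $\psi\theta$ are homotopic.
\item\label{CS:limit} If $A = \varinjlim A_k$ with each $A_k$ separable, then $[[A,B]]_\Hd \cong \varprojlim\, [[A_k, B]]_\Hd$ as topological spaces.
\item\label{CS:conv} The space $[[A,B]]_\Hd$ is Hausdorff. We have $x_i \to x$ if and only if, for every semiprojective map $\eta$ into $A$, $x_i \circ [\eta] = x \circ [\eta]$ for almost all $i$. In particular, $x$ is determined by the classes $x \circ [\eta]$.
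\item\label{CS:iso} If $B$ is separable, every invertible element of $[[A,B]]_\Hd$ is the image of an invertible element of $[[A,B]]$.
\end{enumerate}
\end{theorem}

In \cite{CS}, these are Lemma~1.2, Corollary~1.8, Lemmas~2.2 and~2.7, Theorem~3.10, Corollary~2.9 together with Theorems~3.7 and~3.10, and the corrigendum. Part \eqref{CS:stable} extends a theorem of Blackadar, and part \eqref{CS:iso} rests on work of Dadarlat \cite{Dadarlat94}.

\subsection{Slowly varying families}

For a countably infinite set $J$, put $B_J = \ell^\infty(J,B)/c_0(J,B)$. We regard $B$ as the subalgebra of constant families. Throughout the paper,
\[ I = \NN^2, \qquad \NN = \{1,2,\ldots\}, \qquad e_1 = (1,0), \qquad e_2 = (0,1). \]
For $j = 1,2$, let $\sigma_j$ be the shift $\sigma_j(b)_i = b_{i+e_j}$. A $^*$-homomorphism $\phi \colon A \to B_I$ is \emph{slowly varying} if $\sigma_1\phi = \sigma_2\phi = \phi$.

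Let $J \subseteq I$ be infinite. A \emph{lift over $J$} of a $^*$-homomorphism $\psi \colon A_0 \to B_I$ is a family of $^*$-homomorphisms $(\psi_i \colon A_0 \to B)_{i \in J}$ that represents the composition $A_0 \to B_I \to B_J$. When $J = I$, we just say \emph{lift}. The algebra $B_I$ is the limit of the algebras $\ell^\infty(I \setminus F, B)$, with $F$ finite. Hence $\phi\theta$ has a lift for every $\phi \colon A \to B_I$ and every semiprojective $\theta \colon A_0 \to A$.

\begin{proposition}\label{prop:limit}
Let $A$ be separable and let $\phi \colon A \to B_I$ be slowly varying. There is a unique element $\lim \phi \in [[A,B]]_\Hd$ with the following property. If $A_0$ is separable, $\theta \colon A_0 \to A$ is any $^*$-homomorphism, $J \subseteq I$ is infinite, and $(\phi_i)_{i \in J}$ is a lift of $\phi\theta$ over $J$, then
\[ [\phi_i] \longrightarrow (\lim \phi) \circ [\theta] \qquad \text{as } i \to \infty \text{ in } J. \]
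\end{proposition}

\begin{proof}
Uniqueness follows from Theorem~\ref{thm:CS}\eqref{CS:conv}, since lifts exist when $\theta$ is semiprojective.

For existence, let $(A_k, \mu_k)$ be a shape system for $A$, with canonical maps $\mu_{\infty,k} \colon A_k \to A$. Choose a lift $(\psi^k_i)_{i \in I}$ of $\phi\mu_{\infty,k+1}$ and put $\phi^k_i = \psi^k_i \mu_k$. Then $(\phi_i^k)$ is a lift of $\phi\mu_{\infty,k}$. As $\phi$ is slowly varying, $(\psi^k_{i+e_j})_{i \in I}$ is another lift of $\phi\mu_{\infty,k+1}$. By Theorem~\ref{thm:CS}\eqref{CS:stable}, there is $n$ such that $\phi^k_i$ is homotopic to $\phi^k_{i+e_1}$ and to $\phi^k_{i+e_2}$ whenever $i \notin \{1, \ldots, n\}^2$. The complement of this square is connected in the grid $I$. So $[\phi^k_i]$ takes a single value $x_k$ for almost all $i$.

Both $(\phi^{k+1}_i)$ and $(\psi^k_i)$ lift $\phi\mu_{\infty,k+1}$, so Theorem~\ref{thm:CS}\eqref{CS:stable} also gives $x_{k+1} \circ [\mu_k] = x_k$. By Theorem~\ref{thm:CS}\eqref{CS:limit}, there is $x \in [[A,B]]_\Hd$ with $x \circ [\mu_{\infty,k}] = x_k$ for all $k$.

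Now let $\theta$, $J$, and $(\phi_i)$ be as in the statement. Write an arbitrary semiprojective map into $A_0$ as $\theta_1\theta_2$, with both factors semiprojective. Since $\theta\theta_1$ is semiprojective, $\theta\theta_1 = \mu_{\infty,k}\eta$ for some $k$ and some $^*$-homomorphism $\eta$. The families $(\phi_i\theta_1)$ and $(\phi^k_i\eta)$ lift the same map over $J$. Therefore, for almost all $i \in J$,
\[ [\phi_i\theta_1\theta_2] = [\phi^k_i\eta\theta_2] = x_k \circ [\eta\theta_2] = x \circ [\theta\theta_1\theta_2]. \]
Theorem~\ref{thm:CS}\eqref{CS:conv} gives $[\phi_i] \to x \circ [\theta]$, so we may set $\lim\phi = x$.
\end{proof}

If $\phi$ takes values in $B \subseteq B_I$, then $\lim \phi = [\phi]$. We will also need the homotopy invariance of the limit in the following form.

\begin{lemma}\label{lem:homotopy}
Let $A$, $A'$, and $D$ be separable, and let $\phi \colon A \to B_I$ and $\phi' \colon A' \to B_I$ be slowly varying. Suppose $\xi \in [[D,A]]$ and $\xi' \in [[D,A']]$ satisfy $[[\phi]] \circ \xi = [[\phi']] \circ \xi'$. Then $(\lim\phi) \circ \xi = (\lim\phi') \circ \xi'$ in $[[D,B]]_\Hd$.
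\end{lemma}

\begin{proof}
Write an arbitrary semiprojective map into $D$ as $\theta_0\theta_1\theta_2$, with all three factors semiprojective. By Theorem~\ref{thm:CS}\eqref{CS:genuine}, there are $^*$-homomorphisms $\eta$ and $\eta'$ with $\xi \circ [[\theta_0]] = [[\eta]]$ and $\xi' \circ [[\theta_0]] = [[\eta']]$, and there is a homotopy $h$ from $\phi\eta\theta_1$ to $\phi'\eta'\theta_1$. The codomain of $h$ is
\[ C([0,1], B_I) = \varinjlim C([0,1], \ell^\infty(I \setminus F, B)), \]
so $h\theta_2$ lifts to one of the terms on the right. We obtain homotopies $h_i$, for $i \notin F$, whose initial points lift $\phi\eta\theta_1\theta_2$ and whose final points lift $\phi'\eta'\theta_1\theta_2$. Letting $i \to \infty$ and using Proposition~\ref{prop:limit},
\[ (\lim\phi) \circ \xi \circ [\theta_0\theta_1\theta_2] = (\lim\phi') \circ \xi' \circ [\theta_0\theta_1\theta_2]. \]
Now apply Theorem~\ref{thm:CS}\eqref{CS:conv}.
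\end{proof}

\section{Averaging in a stable corona}\label{sec:average}

In this section and the next, $A$, $B$, and $D$ denote non-zero separable stable $C^*$-algebras. Section~\ref{sec:expectation} introduces a conditional expectation on the corona, and Section~\ref{sec:kernel} identifies its kernel. In Section~\ref{sec:normal} we use it to pass from coronas to sequence algebras.

\subsection{The expectation}\label{sec:expectation}

By Margulis \cite{Margulis} and Sullivan \cite{Sullivan}, the group $SO(5)$ has a countable dense subgroup $\Gamma$ with property (T). Then $\Lambda = \Gamma \times \Gamma$ has property (T) and is dense in $G = SO(5) \times SO(5)$. Fix a finite set $\Sigma \subseteq \Lambda$ and $\kappa > 0$ such that
\begin{equation}\label{eq:T}
\kappa \|\xi - P\xi\| \leq \max_{g \in \Sigma} \|U_g\xi - \xi\|
\end{equation}
for every unitary representation $U$ of $\Lambda$ and every vector $\xi$, where $P$ is the projection onto the invariant vectors.

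Let $V_n$ be the space of spherical harmonics of degree $n-1$ on the $4$-sphere. These are pairwise inequivalent irreducible representations of $SO(5)$, of dimension $n(n+1)(2n+1)/6$. For $i = (n,m) \in I$, put $V_i = V_n \otimes V_m$. The $V_i$ are pairwise inequivalent irreducible representations of $G$, and
\[ \dim V_i \leq \dim V_{i+e_j} \leq 5 \dim V_i. \]
For $o = (1,1)$, the space $V_o$ is one-dimensional. Let $\rho$ be the representation of $G$ on $L = \bigoplus_{i \in I} V_i$, and let $z_i$ be the projection onto $V_i$. Fix isometries $T_1, T_2 \in \cB(L)$ with $T_jV_i \subseteq V_{i+e_j}$.

Put $\hat A = \cK(L) \otimes A$. For $c \in \cB(L)$, we also write $c$ for $c \otimes 1 \in M(\hat A)$ and for its image in $Q(\hat A)$. The group $G$ acts on these algebras by $g \cdot x = \rho(g)x\rho(g)^*$. View $\ell^\infty(I, M(A))$ as a subalgebra of $M(\hat A)$ through $(a_i) \mapsto \sum_i z_i \otimes a_i$. With $\mathrm{tr}_i$ denoting the normalized trace on $\cB(V_i)$, the formula
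\[ \EE(x)_i = (\mathrm{tr}_i \otimes \id)(z_ixz_i) \]
defines a $G$-invariant conditional expectation $\EE \colon M(\hat A) \to \ell^\infty(I, M(A))$. It maps $\hat A$ onto $c_0(I,A)$, and by Schur's lemma, $\EE(x) = \int_G g \cdot x \, dg$ for $x \in \hat A$. So it induces a conditional expectation, denoted by the same letter, from $Q(\hat A)$ onto the subalgebra
\[ \Delta(A) = \ell^\infty(I, M(A))/c_0(I,A). \]
The shifts $\sigma_j$ act on $\Delta(A)$. For $a \in \Delta(A)$ and positive $x \in Q(\hat A)$,
\begin{equation}\label{eq:shift}
T_j^*aT_j = \sigma_j(a) \qquad \text{and} \qquad \EE(T_j^*xT_j) \leq 5\,\sigma_j(\EE(x)).
\end{equation}
To see the inequality, compute $\mathrm{tr}_{i+e_j}$ in an orthonormal basis that extends one of $T_jV_i$.

\subsection{The kernel of the expectation}\label{sec:kernel}

The next two results adapt the argument of \cite{Margulis, Sullivan} for the uniqueness of invariant means. It is essential that the bound in the first one does not depend on $x$.

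\begin{lemma}\label{lem:uniform}
Let $x \in \hat A$ be a self-adjoint contraction with $\EE(x) = 0$, and let $\epsilon > 0$. There are self-adjoint elements $y_g \in \hat A$, for $g \in \Sigma$, of norm at most $R = \kappa^{-2}\epsilon^{-1}$ such that
\[ x \leq 2\epsilon 1 + \sum_{g \in \Sigma} (y_g - g \cdot y_g). \]
\end{lemma}

\begin{proof}
Let $f$ be a positive functional on $\hat A$ of norm at most one. Put $f^g(y) = f(g \cdot y)$ and $\eta = \sum_{g \in \Sigma} \|f - f^g\|$. Represent $\hat A^{**}$ in standard form, let $U$ be the canonical unitary implementation of the action of $\Lambda$, and let $\xi$ be the vector in the positive cone that represents $f$. The Powers--St{\o}rmer inequality gives $\|U_g\xi - \xi\|^2 \leq \eta$ for $g \in \Sigma$; see \cite[Lemma~2.10 and Theorem~3.2]{Haagerup}.

The vector functional of $P\xi$ is $\Lambda$-invariant. Since $G$ acts continuously on $\hat A$, its restriction to $\hat A$ is $G$-invariant, and hence it vanishes at $x$. By \eqref{eq:T},
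\[ f(x) \leq 2\|\xi - P\xi\| \leq 2\kappa^{-1}\eta^{1/2} \leq \epsilon + R\eta. \]
Let $Y$ be the convex set of families $(y_g)_{g \in \Sigma}$ of self-adjoint elements of norm at most $R$. We have shown that
\[ \inf_{y \in Y} f\Big(x - \sum_{g \in \Sigma} (y_g - g \cdot y_g)\Big) = f(x) - R\eta \leq \epsilon. \]
The functionals $f$ form a weak$^*$-compact convex set. By the minimax theorem, there is a single $y \in Y$ for which the expression under the infimum is at most $2\epsilon$ for all $f$.
\end{proof}

\begin{theorem}\label{thm:kernel}
The kernel of $\EE \colon Q(\hat A) \to \Delta(A)$ is the closed linear span of
\[ \{ x - g \cdot x : x \in Q(\hat A),\ g \in \Lambda \}. \]
\end{theorem}

\begin{proof}
The span is contained in the kernel because $\EE$ is invariant. By the Hahn--Banach theorem, it remains to show that every $\Lambda$-invariant bounded functional $f$ on $Q(\hat A)$ vanishes on $\ker \EE$. The real and imaginary parts of $f$ are invariant, and so are the terms of their Jordan decompositions, by uniqueness. So we may assume that $f$ is a state. We view it as a state on $M(\hat A)$ that vanishes on $\hat A$.

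If $x'$ is a self-adjoint lift of an element of $\ker\EE$, then so is $x' - \EE(x')$. After scaling and changing signs, it therefore suffices to prove that $f(x) \leq 0$ for every self-adjoint contraction $x \in M(\hat A)$ with $\EE(x) = 0$.

An approximate unit of $c_0(I,A)$ is one for $\hat A$. Passing to convex combinations to make it quasicentral, we find an increasing approximate unit $(h_n)$ in $c_0(I,A)$ such that the elements $d_n = (h_n - h_{n-1})^{1/2}$, where $h_0 = 0$, satisfy $\|[d_n, x]\| \leq 2^{-n}$. The formula $\Phi((a_n)) = \sum_n d_na_nd_n$ defines a positive unital map $\ell^\infty(\NN, M(\hat A)) \to M(\hat A)$. It is equivariant because the $d_n$ are invariant.

Put $x_n = h_{k_n}xh_{k_n} \in \hat A$, with $k_n$ so large that $\|d_n(x - x_n)d_n\| \leq 2^{-n}$. Then $\EE(x_n) = 0$ and $x - \Phi((x_n)) \in \hat A$. Given $\epsilon > 0$, apply Lemma~\ref{lem:uniform} to each $x_n$ to obtain elements $y_{g,n}$. These are uniformly bounded, so $y_g = \Phi((y_{g,n})_n)$ is defined, and
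\[ \Phi((x_n)) \leq 2\epsilon 1 + \sum_{g \in \Sigma} (y_g - g \cdot y_g). \]
Hence $f(x) = f(\Phi((x_n))) \leq 2\epsilon$.
\end{proof}

This gives a short proof of the following fact, which is the form in which property (T) is used in \cite{Farah23, FS}.

\begin{corollary}\label{cor:mult}
The restriction of $\EE$ to the $\Lambda$-invariant elements of $Q(\hat A)$ is a $^*$-homomorphism.
\end{corollary}

\begin{proof}
If $w$ is invariant, then $w(x - g \cdot x) = wx - g \cdot (wx)$. By Theorem~\ref{thm:kernel}, $w \ker\EE \subseteq \ker\EE$. So $\EE(wx) = \EE(w\EE(x)) = \EE(w)\EE(x)$ for all $x$.
\end{proof}

\subsection{Normalized isomorphisms}\label{sec:normal}

Let $N \subseteq \cB(L)$ be the separable unital $C^*$-algebra generated by $\rho(\Lambda)$, $T_1$, $T_2$, and the projections $z_i$. Write $\nu_A \colon N \to Q(\hat A)$ for the natural map. We call an isomorphism $\alpha \colon Q(\hat A) \to Q(\hat B)$ \emph{normalized} if $\alpha\nu_A = \nu_B$.

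We use the theorem of Elliott and Kucerovsky \cite[Theorem~6]{EK}. It concerns a unital essential extension $0 \to \hat B \to \mathcal E \to N \to 0$ that is \emph{purely large}, meaning that for each $e \in \mathcal E \setminus \hat B$, the algebra $\overline{e\hat Be^*}$ contains a stable subalgebra that is full in $\hat B$. The conclusion is that its Busby map $\tau$ is unitarily equivalent to $\tau \oplus \tau_0$ whenever $\tau_0$ lifts to a unital weakly nuclear $^*$-homomorphism $N \to M(\hat B)$.

\begin{proposition}\label{prop:normalize}
For every isomorphism $\alpha \colon Q(\hat A) \to Q(\hat B)$, there is a unitary $w \in Q(\hat B)$ such that $\Ad w \circ \alpha$ is normalized.
\end{proposition}

\begin{proof}
The lift $c \mapsto c \otimes 1$ of $\nu_A$ is weakly nuclear, as one sees by compressing to finite-dimensional subspaces of $L$. Since $A$ is stable, $\nu_A$ factors unitally through the infinite amplification $N \to \cB(L \otimes \ell^2)$. So $\tau = \nu_A$ satisfies:
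\begin{equation}\label{eq:large}
\text{for each non-zero positive $c \in N$, there is $y$ with $y^*\tau(c)y = 1$.}
\end{equation}
The same holds for $\nu_B$. Condition \eqref{eq:large} is preserved by isomorphisms of coronas, so it also holds for $\alpha\nu_A$ and $\alpha^{-1}\nu_B$.

We claim that a unital map $\tau \colon N \to Q(\hat B)$ satisfying \eqref{eq:large} defines a purely large extension. It is injective, so the extension is essential. Let $e \in M(\hat B)$ lift a non-zero element of $\tau(N)$, and choose $y \in M(\hat B)$ with $y^*ee^*y - 1 \in \hat B$. By stability, there is an isometry $t \in M(\hat B)$ with $\|t^*y^*ee^*yt - 1\| < 1$. After replacing $y$ by $yt(t^*y^*ee^*yt)^{-1/2}$, we have $y^*ee^*y = 1$. Then $v = (ee^*)^{1/2}y$ is an isometry, and $v\hat Bv^*$ is a full stable subalgebra contained in $\overline{e\hat Be^*}$. This proves the claim.

Writing $\sim$ for unitary equivalence in the corona, we obtain
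\[ \alpha\nu_A \sim \alpha\nu_A \oplus \nu_B \qquad \text{and} \qquad \alpha^{-1}\nu_B \sim \alpha^{-1}\nu_B \oplus \nu_A. \]
Up to $\sim$, a direct sum can be formed with any two isometries in the corona whose range projections add up to $1$. So $\alpha$ preserves direct sums, and the second relation gives $\nu_B \sim \nu_B \oplus \alpha\nu_A$. Hence $\alpha\nu_A \sim \nu_B$.
\end{proof}

For $i \in I$, let $q_i \colon \Delta(A) \to Q(A)$ be the map induced by the $i$th coordinate. It identifies the direct summand $z_i\Delta(A)$ with $Q(A)$, and $\bigcap_i \ker q_i = A_I$. Since $V_o$ is one-dimensional, $z_o\Delta(A) = z_oQ(\hat A)z_o$. A normalized isomorphism $\alpha$ therefore restricts on this corner to an isomorphism $\alpha_o \colon Q(A) \to Q(B)$.

\begin{theorem}\label{thm:flat}
Let $\alpha \colon Q(\hat A) \to Q(\hat B)$ be normalized, and define $\alpha^\flat \colon \Delta(A) \to \Delta(B)$ by $\alpha^\flat(a) = \EE(\alpha(a))$.
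\begin{enumerate}
\item\label{flat:iso} $\alpha^\flat$ is an isomorphism, and $(\beta\alpha)^\flat = \beta^\flat\alpha^\flat$ for every normalized $\beta \colon Q(\hat B) \to Q(\hat D)$.
\item\label{flat:shift} $\alpha^\flat\sigma_j = \sigma_j\alpha^\flat$ for $j = 1,2$.
\item\label{flat:coord} $q_i\alpha^\flat = \alpha_oq_i$ for all $i \in I$. In particular, $\alpha^\flat(A_I) = B_I$.
\item\label{flat:linear} $\alpha^\flat(f) = f$ for all $f \in \ell^\infty(I)$.
\end{enumerate}
\end{theorem}

\begin{proof}
\eqref{flat:iso} The map $\alpha$ is $\Lambda$-equivariant, so $\alpha(a)$ is invariant for $a \in \Delta(A)$. By Corollary~\ref{cor:mult}, $\alpha^\flat$ is a $^*$-homomorphism. By Theorem~\ref{thm:kernel}, $\beta$ maps $\ker\EE$ into $\ker\EE$, and so $\EE\beta\EE = \EE\beta$. This gives $(\beta\alpha)^\flat = \beta^\flat\alpha^\flat$. As $\id^\flat = \id$, the map $(\alpha^{-1})^\flat$ is inverse to $\alpha^\flat$.

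\eqref{flat:shift} Let $a \in \Delta(A)$ and put $y = \alpha(a) - \alpha^\flat(a)$. Then $y$ is invariant and $\EE(y) = 0$, so $\EE(y^*y) = 0$. By the Schwarz inequality and \eqref{eq:shift},
\[ \EE(T_j^*yT_j)^*\,\EE(T_j^*yT_j) \leq \EE(T_j^*y^*yT_j) \leq 5\,\sigma_j(\EE(y^*y)) = 0. \]
Since $\alpha$ fixes $T_j$, it follows that
\[ \alpha^\flat(\sigma_j(a)) = \EE(T_j^*\alpha(a)T_j) = \EE(T_j^*\alpha^\flat(a)T_j) = \sigma_j(\alpha^\flat(a)). \]

\eqref{flat:coord} We have $\alpha^\flat(z_i) = z_i$, so there are isomorphisms $\alpha_i \colon Q(A) \to Q(B)$ with $q_i\alpha^\flat = \alpha_iq_i$. For $i = o$, this is the map defined before the theorem. As $q_i\sigma_j = q_{i+e_j}$, part \eqref{flat:shift} gives $\alpha_{i+e_j} = \alpha_i$. So all the $\alpha_i$ are equal.

\eqref{flat:linear} The element $b = \alpha^\flat(f) - f$ is central in $\Delta(B)$, and it belongs to $B_I$ by \eqref{flat:coord}. Represent it by a family $(b_i)$ in $B$. Since $B$ is stable, there are unitaries $u_i \in M(B)$ with $\|b_i^*u_ib_i\| \to 0$. For $u = (u_i)$, we get $b^*bu = b^*ub = 0$. Hence $b = 0$.
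\end{proof}

\section{The shape class of an isomorphism}\label{sec:class}

We now prove Theorem~\ref{thm:main}. The class $\Sh(\alpha)$ is defined in Section~\ref{sec:def}. Sections~\ref{sec:comp} and~\ref{sec:ext} treat composition and extensions, respectively.

\subsection{Definition of the class}\label{sec:def}

For each stable algebra $A$, fix a unitary $R_A \colon A \to L \otimes A$ of Hilbert $A$-modules. It implements an isomorphism $\iota_A \colon A \to \hat A$. We use the same symbol for an isomorphism of $C^*$-algebras and for the isomorphism it induces between their coronas.

A \emph{normal form} of an isomorphism $\alpha \colon Q(A) \to Q(B)$ is a normalized isomorphism
\[ \tilde\alpha = \Ad w \circ \iota_B\alpha\iota_A^{-1}, \]
where $w \in Q(\hat B)$ is unitary. Normal forms exist by Proposition~\ref{prop:normalize}. By Theorem~\ref{thm:flat}, the restriction of $\tilde\alpha^\flat$ to the constant families is a slowly varying $^*$-homomorphism $A \to B_I$.

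\begin{definition}
The \emph{shape class} of $\alpha$ is $\Sh(\alpha) = \lim\, (\tilde\alpha^\flat|_A) \in [[A,B]]_\Hd$.
\end{definition}

\begin{lemma}\label{lem:welldefined}
The shape class does not depend on the normal form, and it is unchanged when $\alpha$ is followed by an inner automorphism. If $\alpha$ is induced by an isomorphism $\theta \colon A \to B$, then $\Sh(\alpha) = [\theta]$.
\end{lemma}

\begin{proof}
Any other normal form is $\Ad w' \circ \tilde\alpha$ for a unitary $w'$ that commutes with $\nu_B(N)$. In particular, $w'$ is $\Lambda$-invariant. By Corollary~\ref{cor:mult}, $\EE(w')$ is a unitary in $\Delta(B)$ and
\[ (\Ad w' \circ \tilde\alpha)^\flat = \Ad \EE(w') \circ \tilde\alpha^\flat. \]
If $(w_i)$ represents $\EE(w')$, polar decomposition gives unitaries $u_i \in M(B)$ with $\|u_i - w_i\| \to 0$. Changing the normal form therefore replaces a lift $(\phi_i)$ in Proposition~\ref{prop:limit} by $(\Ad u_i \circ \phi_i)$. The unitary group of $M(B)$ is path connected \cite{CuntzHigson}, so the limit is unchanged.

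The second assertion holds because the two isomorphisms have the same normal forms. For the third, $\id \otimes \theta \colon \hat A \to \hat B$ induces a normalized isomorphism. It differs from $\iota_B\theta\iota_A^{-1}$ by conjugation with the unitary $R_B(R_A \otimes_\theta 1)^*$, so it is a normal form of $\alpha$. Finally, $(\id \otimes \theta)^\flat$ restricts to $\theta$ on $A$.
\end{proof}

\subsection{Composition}\label{sec:comp}

For $J \subseteq I$, we say that two maps into $B_I$ \emph{agree over $J$} if they become equal after multiplication by the indicator function of $J$. By Theorem~\ref{thm:flat}\eqref{flat:linear}, this relation is preserved by composition with $\tilde\beta^\flat$, for any normalized $\tilde\beta$.

\begin{theorem}\label{thm:comp}
If $\alpha \colon Q(A) \to Q(B)$ and $\beta \colon Q(B) \to Q(D)$ are isomorphisms, then $\Sh(\beta\alpha) = \Sh(\beta) \circ \Sh(\alpha)$.
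\end{theorem}

\begin{proof}
Choose normal forms $\tilde\alpha$ and $\tilde\beta$. Then $\tilde\beta\tilde\alpha$ is a normal form of $\beta\alpha$. By Theorem~\ref{thm:flat}\eqref{flat:iso}, the slowly varying maps
\[ \phi = \tilde\alpha^\flat|_A, \qquad \psi = \tilde\beta^\flat|_B, \qquad \chi = \tilde\beta^\flat\phi \]
have limits $\Sh(\alpha)$, $\Sh(\beta)$, and $\Sh(\beta\alpha)$, respectively. Write an arbitrary semiprojective map into $A$ as a composition of semiprojective maps
\[ \theta \colon A_2 \xrightarrow{\theta_2} A_1 \xrightarrow{\theta_1} A_0 \xrightarrow{\theta_0} A. \]
It suffices to show that $\Sh(\beta\alpha) \circ [\theta] = \Sh(\beta) \circ \Sh(\alpha) \circ [\theta]$.

Choose a lift of $\phi\theta_0$, and let $\phi_n \colon A_0 \to B$ be its term at $(n,1)$. Let $\phi' \colon A_0 \to B_I$ be represented by the family whose term at $(n,m)$ is $\phi_n$ for all $m$. Put $\chi' = \tilde\beta^\flat\phi'$, and choose a lift $(\chi_{n,m})$ of $\chi'\theta_1$. We make three observations.

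First, $\sigma_2\phi' = \phi'$, and hence $\sigma_2\chi' = \chi'$. By Theorem~\ref{thm:CS}\eqref{CS:stable}, $\chi_{n,m}\theta_2$ and $\chi_{n,m+1}\theta_2$ are homotopic for all but finitely many pairs $(n,m)$. So for almost all $n$,
\begin{equation}\label{eq:row}
[\chi_{n,m}\theta_2] = [\chi_{n,1}\theta_2] \qquad \text{for \emph{every} } m \in \NN.
\end{equation}

Second, $\phi'$ and $\phi\theta_0$ agree over $\NN \times \{1\}$, and hence so do $\chi'$ and $\chi\theta_0$. Thus $(\chi_{n,1})_n$ is a lift of $\chi\theta_0\theta_1$ over $\NN \times \{1\}$. By Proposition~\ref{prop:limit} and Theorem~\ref{thm:CS}\eqref{CS:conv}, for almost all $n$,
\begin{equation}\label{eq:column}
[\chi_{n,1}\theta_2] = \Sh(\beta\alpha) \circ [\theta] \qquad \text{and} \qquad [\phi_n\theta_1\theta_2] = \Sh(\alpha) \circ [\theta].
\end{equation}

Third, fix $n$ for which \eqref{eq:row} and \eqref{eq:column} hold. Over $\{n\} \times \NN$, the map $\phi'$ agrees with the constant map $\phi_n \colon A_0 \to B \subseteq B_I$. So $\chi'$ agrees there with $\psi\phi_n$, and $(\chi_{n,m})_m$ is a lift of $\psi\phi_n\theta_1$ over $\{n\} \times \NN$. Therefore, for $m$ sufficiently large,
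\[ [\chi_{n,m}\theta_2] = \Sh(\beta) \circ [\phi_n\theta_1\theta_2]. \]
Together with \eqref{eq:row} and \eqref{eq:column}, this gives the required equality.
\end{proof}

\subsection{The action on extensions}\label{sec:ext}

For a separable $C^*$-algebra $C$ and $\tau \colon C \to Q(A)$, let
\[ \mathcal E_\tau = \{ (a,c) \in M(A) \oplus C : a + A = \tau(c) \} \]
be the extension algebra. The only property of the Connes--Higson class that we need is its naturality with respect to morphisms of extensions of separable $C^*$-algebras \cite[Chapter~5]{GHT}.

\begin{lemma}\label{lem:inner}
Let $\tilde\alpha$ be a normal form of $\alpha \colon Q(A) \to Q(B)$. Then $\partial_{\tilde\alpha_o\tau} = \partial_{\alpha\tau}$ for every $\tau \colon C \to Q(A)$ with $C$ separable.
\end{lemma}

\begin{proof}
Let $v_A \in M(A)$ be the isometry obtained by composing the inclusion $A = V_o \otimes A \subseteq L \otimes A$ with $R_A^*$. The embedding of $Q(A)$ onto the corner $z_oQ(\hat A)z_o$ is $\iota_A \circ \Ad v_A$, and similarly for $B$. Write $\tilde\alpha = \Ad w \circ \iota_B\alpha\iota_A^{-1}$. Since $\tilde\alpha(z_o) = z_o$, the isometries $\iota_B^{-1}(w)\alpha(v_A)$ and $v_B$ have the same range projection in $Q(B)$. Hence $u = v_B^*\iota_B^{-1}(w)\alpha(v_A)$ is unitary, and $\tilde\alpha_o = \Ad u \circ \alpha$.

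Let $j \colon B \to M_2(B)$ be the corner embedding, which is a homotopy equivalence as $B$ is stable. The unitary $u \oplus u^*$ lifts to a unitary $u' \in M_2(M(B))$ in the path component of $1$. By naturality,
\[ [[j]] \circ \partial_{\tilde\alpha_o\tau} = \partial_{\tilde\alpha_o\tau \oplus 0} = [[\Ad u']] \circ \partial_{\alpha\tau \oplus 0} = [[j]] \circ \partial_{\alpha\tau}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Parts \eqref{main:functor} and \eqref{main:trivial} follow from Lemma~\ref{lem:welldefined} and Theorem~\ref{thm:comp}. They show that $\Sh(\alpha^{-1})$ is inverse to $\Sh(\alpha)$.

For \eqref{main:ext}, fix a normal form $\tilde\alpha$, and put $\phi = \tilde\alpha^\flat|_A$ and $\tau' = \tilde\alpha_o\tau$. The algebra
\[ \mathcal F = \{ (b,c) \in \Delta(B) \oplus C : q_i(b) = \tau'(c) \text{ for all } i \in I \} \]
is an extension of $C$ by $B_I$. Regard multipliers as constant families. By Theorem~\ref{thm:flat}\eqref{flat:coord}, there are morphisms of extensions
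\[ \mathcal E_\tau \to \mathcal F, \quad (a,c) \mapsto (\tilde\alpha^\flat(a), c), \qquad \text{and} \qquad \mathcal E_{\tau'} \to \mathcal F, \quad (b,c) \mapsto (b,c). \]
Both induce the identity on $C$. On the ideals, they are $\phi$ and the inclusion $\phi' \colon B \to B_I$. Their images generate a separable extension of $C$ by a subalgebra of $B_I$. Applying naturality to this extension gives
\[ [[\phi]] \circ \partial_\tau = [[\phi']] \circ \partial_{\tau'} \quad \text{in } [[SC, B_I]]. \]
Since $\lim\phi' = [\id_B]$, Lemmas~\ref{lem:homotopy} and~\ref{lem:inner} yield $\Sh(\alpha) \circ \partial_\tau = \partial_{\tau'} = \partial_{\alpha\tau}$ in $[[SC,B]]_\Hd$.
\end{proof}

\section{Applications}\label{sec:applications}

We first deduce Theorem~\ref{thm:rigid}. We then prove Theorem~\ref{thm:type}, which uses the group $\Gamma$ and shape systems but not Theorem~\ref{thm:main}.

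\subsection{Rigidity of stable coronas}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
A stable algebra with zero corona is zero, so we may assume that $A$ and $B$ are non-zero. Let $\alpha \colon Q(A) \to Q(B)$ be an isomorphism.

By Theorems~\ref{thm:main} and~\ref{thm:CS}\eqref{CS:iso}, $\Sh(\alpha)$ is the image of an invertible element $\xi \in [[A,B]]$. Isomorphism in the asymptotic category implies shape equivalence \cite{Dadarlat94}, and suspending $\xi$ gives an $E$-equivalence. This proves \eqref{rigid:shape}.

By Theorem~\ref{thm:flat}, $\tilde\alpha^\flat$ restricts to an $\ell^\infty(I)$-linear isomorphism $A_I \to B_I$. Identify $\NN$ with $I$. The ultrapower $A_\omega$ is the quotient of $A_I$ by the closure of the set of elements annihilated by the indicator function of some member of $\omega$, and likewise for $B$. This proves \eqref{rigid:ultra}.

Since $\mathbb C$ is semiprojective, Theorem~\ref{thm:CS}\eqref{CS:genuine} shows that $\xi$ and its inverse send classes of projections to classes of projections. So $\xi$ induces an isomorphism $K_0(A) \to K_0(B)$ that preserves the positive cone and the dimension range. Now \eqref{rigid:AF} follows from Elliott's classification of AF algebras \cite{Elliott76}.
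\end{proof}

\subsection{The type of the unilateral shift}

We use the convention $\ind = \dim\ker - \dim\operatorname{coker}$, so that $\ind s = -1$. Any lift of a left invertible element of $M_d(\cQ)$ has closed range and finite-dimensional kernel. Such an element therefore has an index in $\mathbb Z \cup \{-\infty\}$. This index is locally constant and additive under direct sums. It is unchanged under conjugation by a unitary matrix over $\cQ$, square or not, since such a matrix lifts to a Fredholm operator. In particular, two isometries at distance less than $1$ have the same index.

Kazhdan projections were used in \cite{Wassermann, MT} to produce extensions with no inverse. We use one to construct a unitary whose index is constrained in sign. Let $p \in C^*(\Gamma)$ be the Kazhdan projection, which acts in every representation as the projection onto the invariant vectors. Let $W$ be the defining representation of $SO(5)$ on $\mathbb C^5$.

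Let $F$ be the universal unital $C^*$-algebra generated by a unitary representation $r$ of $\Gamma$, the entries of a unitary $6 \times 5$ matrix $U$, and an isometry $X$, subject to the following relations:
\begin{enumerate}
\item $U(W(g) \otimes r(g)) = (1_6 \otimes r(g))U$ for all $g \in \Gamma$;
\item $X$ commutes with $r(\Gamma)$ and with the entries of $U$ and $U^*$;
\item $(1 - XX^*)r(p) = 0$.
\end{enumerate}
The algebra $F$ is finitely generated because $\Gamma$ is. It contains the unitary
\[ v = Xr(p) + 1 - r(p). \]

\begin{lemma}\label{lem:model}
If $u \in \cQ$ is a unitary of negative index, there is a unital $^*$-homomorphism $F \to \cQ$ that sends $v$ to $u$.
\end{lemma}

\begin{proof}
We choose multiplicities by evaluating characters at a real point, as in the definition of quantum dimensions. Let $V$ be a non-zero finite-dimensional representation of $SO(5)$. On the circle of rotations in the first two coordinates, its character is a Laurent polynomial $\chi_V(z)$ with non-negative integer coefficients. These rotations are conjugate in $SO(5)$ to their inverses, so $\chi_V$ is an integer polynomial in $z + z^{-1}$. Let $t > 0$ satisfy $t + t^{-1} = 3$, and put $m(V) = \chi_V(t)$. This is a positive integer. The function $m$ is additive and multiplicative, with $m(\mathbb C) = 1$ and $m(W) = t + t^{-1} + 3 = 6$.

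Let $\pi$ be the representation of $SO(5)$ that contains each irreducible $V$ exactly $m(V)$ times, and let $H_0$ be its Hilbert space. As $W$ is self-dual, the multiplicity of $V$ in $W \otimes \pi$ is
\[ \sum_{V'} m(V')\,[W \otimes V' : V] = \sum_{V'} m(V')\,[W \otimes V : V'] = m(W \otimes V) = 6m(V). \]
So there is a unitary $U_\pi \colon \mathbb C^5 \otimes H_0 \to \mathbb C^6 \otimes H_0$ intertwining $W \otimes \pi$ and $1_6 \otimes \pi$. The projection $\pi(p)$ has rank one, since $\Gamma$ is dense.

Let $S$ be the unilateral shift on $\ell^2$ and let $k = -\ind u$. On $H_0 \otimes \ell^2$, the operators $\pi(g) \otimes 1$, $U_\pi \otimes 1$, and $1 \otimes S^k$ satisfy the first two relations, and they satisfy the third modulo finite-rank operators. We obtain a unital $^*$-homomorphism $F \to \cQ$ sending $v$ to a unitary of index $-k$. This unitary and $u$ both have the whole circle as spectrum, so they are unitarily equivalent by \cite{BDF}.
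\end{proof}

The opposite sign is excluded before one reaches the limit of a shape system. This is what makes the obstruction stable under small perturbations.

\begin{theorem}\label{thm:inequality}
There are a separable unital $C^*$-algebra $F_0$, a unital semiprojective map $\theta \colon F_0 \to F$, and a unitary $v_0 \in F_0$ with $\theta(v_0) = v$, such that $\ind \tau(v_0) \leq 0$ for every unital $^*$-homomorphism $\tau \colon F_0 \to \cQ$.
\end{theorem}

\begin{proof}
Tensor products with $C^*(\Gamma)$ in this proof are maximal. For any $C^*$-algebra $Y$, define a $^*$-homomorphism
\[ \delta \colon Y \otimes C^*(\Gamma) \to M_5(Y \otimes C^*(\Gamma)), \qquad \delta(y \otimes g) = W(g) \otimes y \otimes g. \]
For $x \in Y \otimes C^*(\Gamma)$ and a finite-dimensional unitary representation $V$ of $\Gamma$, let $x_V \in M_{\dim V}(Y)$ be obtained by applying $V$ in the last factor. Up to the order of the tensor factors, $\delta(x)_V = x_{W \otimes V}$.

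Let $P \in F \otimes C^*(\Gamma)$ be the image of $p$ under the representation $g \mapsto r(g) \otimes g$. It commutes with $X \otimes 1$, so
\[ w = (X \otimes 1)P + 1 - P \]
is an isometry. Its value at the trivial representation is $w_{\mathbb C} = v$. The first relation gives $U\delta(P)U^* = 1_6 \otimes P$, and the second gives $U(1_5 \otimes X)U^* = 1_6 \otimes X$. Hence $U\delta(w)U^* = 1_6 \otimes w$.

Take a shape system $(F_k)$ for $F$. After lifting the unit to a projection and passing to corners, we may assume that the system is unital; the maps $F_k \to F$ remain surjective and semiprojective. We have $F \otimes C^*(\Gamma) = \varinjlim F_k \otimes C^*(\Gamma)$. By polar decomposition, for large $k$, the matrix $U$ lifts to a unitary matrix $U_0$ over $F_k$, and $w$ lifts to an isometry $w_0 \in F_k \otimes C^*(\Gamma)$. After increasing $k$, we may also assume that the isometry $v_0 = (w_0)_{\mathbb C}$ is unitary and that
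\begin{equation}\label{eq:stage}
\|U_0\delta(w_0)U_0^* - 1_6 \otimes w_0\| < 1.
\end{equation}
Let $F_0$ be this $F_k$, and let $\theta$ be the canonical map.

Given a unital $^*$-homomorphism $\tau \colon F_0 \to \cQ$, consider the isometry $x = (\tau \otimes \id)(w_0) \in \cQ \otimes C^*(\Gamma)$. Applying $\tau \otimes V$ to \eqref{eq:stage} shows that $\ind x_{W \otimes V} = 6 \ind x_V$ for every $V$. Therefore
\begin{equation}\label{eq:growth}
\ind x_{W^{\otimes n}} = 6^n \ind \tau(v_0) \qquad \text{for all } n \in \NN.
\end{equation}

On the other hand, write $\cQ = \cB(H)/\cK$ and lift $x$ to $Z \in \cB(H) \otimes C^*(\Gamma)$. The maximal tensor product is exact, so $Z^*Z - 1 \in \cK \otimes C^*(\Gamma)$. Choose a finite-rank projection $e \in \cB(H)$ with
\[ \big\| \big((1-e) \otimes 1\big)(Z^*Z - 1)\big((1-e) \otimes 1\big) \big\| < 1. \]
Then $Z_V$ is injective on $(1-e)H \otimes V$ for every $V$, and so
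\[ \ind x_V \leq \dim\ker Z_V \leq \operatorname{rank}(e) \dim V. \]
With \eqref{eq:growth}, this gives $6^n \ind\tau(v_0) \leq 5^n \operatorname{rank}(e)$ for all $n$. Hence $\ind\tau(v_0) \leq 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Choose contractions $\bar x = (x_1, \ldots, x_N)$ that generate $F$, with $x_1 = v$. Let $f_1, f_2, \ldots$ list the $^*$-polynomials in $N$ variables with coefficients in $\mathbb Q + i\mathbb Q$, constant terms allowed. Consider the existential formulas
\[ \varphi_n(y_1) = \inf_{\|y_2\|, \ldots, \|y_N\| \leq 1} \ \max_{j \leq n} \big( \|f_j(\bar y)\| - \|f_j(\bar x)\| \big)_+. \]
By Lemma~\ref{lem:model}, each $\varphi_n$ vanishes on the unitaries of negative index. We claim that for some $n$, we have $\varphi_n(u) \geq 1/n$ for all unitaries $u$ of positive index.

If not, choose unitaries $u_n$ of positive index with $\varphi_n(u_n) < 1/n$. The tuples that witness these inequalities define a unital $^*$-homomorphism $F \to \cQ_\NN$ sending $v$ to $(u_n)$. Its composition with the map $\theta$ of Theorem~\ref{thm:inequality} lifts to $^*$-homomorphisms $\tau_n \colon F_0 \to \cQ$. For large $n$, the map $\tau_n$ is unital and $\|\tau_n(v_0) - u_n\| < 1$. Then $\ind u_n = \ind\tau_n(v_0) \leq 0$, a contradiction. This proves the first assertion, and with it the statement about $s$ and $s^*$.

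Next we show that existential formulas determine the index of any unitary $u \in \cQ$. Let $k \geq 1$. If $k$ divides $\ind u$, then $u$ has a unitary $k$th root: either $u$ lifts to a unitary, or it is unitarily equivalent to a power of $s^k$. Conversely, if $\|u - y^k\| < 1$, then $y$ is invertible and $\ind u = k \ind y$. So the formulas $\inf_{\|y\| \leq 1} \|u - y^k\|$ determine $|\ind u|$, and the first part of the proof determines the sign.

Finally, suppose that all existential formulas agree on the normal elements $a, b \in \cQ$. Then every $^*$-polynomial has the same norm at $a$ and at $b$, so they have the same spectrum. For $\lambda$ outside the spectrum, the function $h_\lambda(z) = (z - \lambda)/|z - \lambda|$ is a uniform limit of $^*$-polynomials on the spectrum. Hence all existential formulas agree on the unitaries $h_\lambda(a)$ and $h_\lambda(b)$, and so $\ind(a - \lambda) = \ind(b - \lambda)$. By the Brown--Douglas--Fillmore theorem \cite{BDF}, $a$ and $b$ are unitarily equivalent. The converse is clear.
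\end{proof}

\begin{thebibliography}{99}

\bibitem{Blackadar85}
B.~Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. \textbf{56} (1985), 249--275.

\bibitem{BDF}
L.~G. Brown, R.~G. Douglas, and P.~A. Fillmore, \emph{Unitary equivalence modulo the compact operators and extensions of $C^*$-algebras}, Proceedings of a Conference on Operator Theory, Lecture Notes in Math., vol. 345, Springer, 1973, 58--128.

\bibitem{CS}
J.~R. Carri\'on and C.~Schafhauser, \emph{A topology on $E$-theory}, J. Lond. Math. Soc. (2) \textbf{109} (2024); with the corrigendum appended to the arXiv version.

\bibitem{CH}
A.~Connes and N.~Higson, \emph{D\'eformations, morphismes asymptotiques et $K$-th\'eorie bivariante}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 101--106.

\bibitem{CuntzHigson}
J.~Cuntz and N.~Higson, \emph{Kuiper's theorem for Hilbert modules}, Operator algebras and mathematical physics, Contemp. Math., vol. 62, Amer. Math. Soc., 1987, 429--435.

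\bibitem{Dadarlat94}
M.~Dadarlat, \emph{Shape theory and asymptotic morphisms for $C^*$-algebras}, Duke Math. J. \textbf{73} (1994), 687--711.

\bibitem{Elliott74}
G.~A. Elliott, \emph{Derivations of matroid $C^*$-algebras. II}, Ann. of Math. (2) \textbf{100} (1974), 407--422.

\bibitem{Elliott76}
G.~A. Elliott, \emph{On the classification of inductive limits of sequences of semisimple finite-dimensional algebras}, J. Algebra \textbf{38} (1976), 29--44.

\bibitem{EK}
G.~A. Elliott and D.~Kucerovsky, \emph{An abstract Voiculescu--Brown--Douglas--Fillmore absorption theorem}, Pacific J. Math. \textbf{198} (2001), 385--409.

\bibitem{Farah11}
I.~Farah, \emph{All automorphisms of the Calkin algebra are inner}, Ann. of Math. (2) \textbf{173} (2011), 619--661.

\bibitem{Farah14}
I.~Farah, \emph{Logic and operator algebras}, Proceedings of the International Congress of Mathematicians (Seoul, 2014), vol. II, 15--39.

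\bibitem{Farah23}
I.~Farah, \emph{The Calkin algebra, Kazhdan's property (T), and strongly self-absorbing $C^*$-algebras}, arXiv:2208.12301.

\bibitem{FGVV}
I.~Farah, S.~Ghasemi, A.~Vaccaro, and A.~Vignati, \emph{Corona rigidity}, arXiv:2201.11618.

\bibitem{FH}
I.~Farah and I.~Hirshberg, \emph{The Calkin algebra is not countably homogeneous}, Proc. Amer. Math. Soc. \textbf{144} (2016), 5351--5357.

\bibitem{FS}
I.~Farah and G.~Szab\'o, \emph{Coronas and strongly self-absorbing $C^*$-algebras}, arXiv:2411.02274.

\bibitem{GHT}
E.~Guentner, N.~Higson, and J.~Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~703.

\bibitem{Haagerup}
U.~Haagerup, \emph{The standard form of von Neumann algebras}, Math. Scand. \textbf{37} (1975), 271--283.

\bibitem{MT}
V.~Manuilov and K.~Thomsen, \emph{On the lack of inverses to $C^*$-extensions related to property T groups}, Canad. Math. Bull. \textbf{50} (2007), 268--283.

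\bibitem{Margulis}
G.~A. Margulis, \emph{Some remarks on invariant means}, Monatsh. Math. \textbf{90} (1980), 233--235.

\bibitem{MV}
P.~McKenney and A.~Vignati, \emph{Forcing axioms and coronas of $C^*$-algebras}, arXiv:1806.09676.

\bibitem{PW}
N.~C. Phillips and N.~Weaver, \emph{The Calkin algebra has outer automorphisms}, Duke Math. J. \textbf{139} (2007), 185--202.

\bibitem{Sullivan}
D.~Sullivan, \emph{For $n>3$ there is only one finitely additive rotationally invariant measure on the $n$-sphere defined on all Lebesgue measurable subsets}, Bull. Amer. Math. Soc. (N.S.) \textbf{4} (1981), 121--123.

\bibitem{Wassermann}
S.~Wassermann, \emph{$C^*$-algebras associated with groups with Kazhdan's property T}, Ann. of Math. (2) \textbf{134} (1991), 423--431.

\end{thebibliography}

\end{document}
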